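# Limit theorems for the solution of the random assignment problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** The optimal cost of the random assignment problem is now known to be asymptotically normal, but the optimal permutation has been understood only at the level of laws of large numbers. We determine its fluctuations. (a) Every local statistic of the optimal assignment is asymptotically normal at scale $\sqrt n$ about its limiting value, with no continuity assumption on the statistic. (b) The empirical distribution of the matched costs satisfies a Donsker theorem with an explicit covariance. (c) For exponential costs, the number of rows matched to their cheapest column has exactly the law of a sum of independent Bernoulli variables. The proofs represent the solved problem as a sparse random graph with independent vertex labels, tilted by the exponential of the Anderson–Darling statistic.

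## 1 Introduction

Let $C=(C_{ij})$ be an $n\times n$ matrix of i.i.d. nonnegative costs, and let $\pi$ be a permutation minimizing $\sum_i C_{i\pi(i)}$. We make one assumption on the costs, which holds for the standard exponential and uniform laws.

**(A)** On some interval $[0,x_0]$ the law of $C_{11}$ has a density $\varrho$ with $|\varrho(x)-1|\le c\,x^{\alpha}$, where $c<\infty$ and $\alpha>1/2$.

Rescale the costs and relabel the columns so that the solution lies on the diagonal:
$$
Y_{ij}:=nC_{i\pi(j)},\qquad W_i:=Y_{ii},\qquad R_i:=1+\#\{j:Y_{ij}<W_i\}.
$$
Thus $W_i$ is the cost paid by row $i$, and $R_i$ is the rank of that cost within the row. Aldous (2001) proved that
$$
\mathrm P(W_1>t)\to \frac{t}{e^t-1}\qquad\text{and}\qquad \mathrm P(R_1=k)\to2^{-k}. \tag{1.1}
$$
Mordant (2026) recently proved the central limit theorem (CLT) for the optimal value $\sum_iW_i$. To our knowledge, the fluctuations about (1.1) have remained open, and even their order is unknown. The difficulty is that changing one entry moves the optimal value very little, but can reroute $\pi$ along a long alternating cycle. Methods that bound the influence of single entries therefore do not apply directly.

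We treat a general class of statistics. Fix $K\ge0$ and an integer $r\ge0$. Let $\Gamma(Y)$ be the directed graph on $\{1,\dots,n\}$ in which vertex $i$ has weight $W_i$, and the arc $(i,j)$, $i\ne j$, is present with weight $Y_{ij}$ whenever
$$
Y_{ij}\le K+W_i+W_j .
$$
Let $B_i$ be the ball of radius $r$ about $i$ in $\Gamma(Y)$, with distances ignoring orientation, viewed as a rooted weighted digraph up to isomorphism. A *local statistic* is a sum
$$
S_n(\phi):=\sum_{i=1}^n\phi(B_i),
$$
where $\phi$ is Borel and is bounded by a polynomial in the number of vertices and the largest vertex weight of the ball. Examples include the optimal value, sums of bounded functions of $(W_i,R_i)$, and the number of matched entries that are minimal in both their row and their column.

Our main results are the next two theorems.

**Theorem 1.1 (Asymptotic normality).** *Assume (A). For every local statistic there are constants $m(\phi)\in\mathbb R$ and $\sigma^2(\phi)\in[0,\infty)$, which do not depend on the law of the costs, such that*
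$$
\frac{S_n(\phi)-n\,m(\phi)}{\sqrt n}\longrightarrow N\big(0,\sigma^2(\phi)\big)\quad\text{in distribution}.
$$
*Any finite family of local statistics converges jointly to a Gaussian vector.*

Let $F(x):=1/(1+e^{-x})$ be the logistic distribution function and $f:=F(1-F)$ its density. For $t\ge0$ put
$$
g_t(x):=\frac{F(x-t)}{F(x)},\qquad J_t(x):=\frac1{f(x)}\int_x^{x+t}g_t(y)\{F(x)-F(y-t)\}\,\mathrm dF(y).
$$

**Theorem 1.2 (Empirical process).** *Assume (A). The process*
$$
G_n(t):=\sqrt n\Big(\frac1n\#\{i:W_i>t\}-\frac t{e^t-1}\Big)
$$
*converges weakly in $\ell^\infty(0,\infty)$ to a tight centered Gaussian process $G$ with*
$$
\operatorname{Cov}[G(s),G(t)]=\int\big(g_{s\vee t}-g_sg_t+J_sJ_t\big)\,\mathrm dF. \tag{1.2}
$$

Two propositions give more information on the ranks.

**Proposition 1.1 (Row minima).** *Let $N_n:=\#\{i:R_i=1\}$. If the costs are exponential, then for every $n$,*
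$$
\mathrm E\big[z^{N_n}\big]=\prod_{k=1}^n\Big(1-\frac kn+\frac kn\,z\Big).
$$
*In particular $\operatorname{Var}[N_n]=(n^2-1)/(6n)$. Under (A), $(N_n-n/2)/\sqrt n\to N(0,1/6)$ in distribution.*

**Proposition 1.2 (Nondegeneracy).** *If $\phi$ is a bounded function of $(W_i,R_i)$ that is not almost everywhere constant on $(0,\infty)\times\{1,2,\dots\}$, then $\sigma^2(\phi)>0$.*

**Remark 1.1.** The constant $m(\phi)$ is the limit in probability of $S_n(\phi)/n$, so it agrees with (1.1). For example, for each $k$, the number of rows that receive their $k$-th choice is $2^{-k}n$ plus a nondegenerate Gaussian term of order $\sqrt n$. A formula for $\sigma^2(\phi)$ is given in (1.6).

**Remark 1.2.** Theorems 1.1 and 1.2 assert convergence in law, and we do not claim convergence of moments. We also do not treat non-bipartite matching, or cost densities that vanish or diverge at zero.

### 1.1 Related literature

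The following results are the closest to ours.

1. Mézard and Parisi (1985) predicted the limit $\pi^2/6$ of the optimal cost and the law of a matched cost. Houdayer, Boutet de Monvel and Martin (1998) conjectured the rank law in (1.1). Aldous (2001) proved these statements by local weak convergence, a method that gives no rate.
2. For exponential costs, Linusson and Wästlund (2004) and Nair, Prabhakar and Sharma (2005) found the exact mean of the optimal value. Wästlund (2005, 2026) obtained its variance and a recursion for its moment generating function.
3. Cao (2021) proved CLTs for the values of several sparse optimization problems, including diluted matching, by the method of Chatterjee (2008).
4. Mordant (2026) proved the CLT for the optimal value with uniform costs. We take from that work the change of variables to a uniformly rooted dual solution, with the resulting count of trees and law of the potentials. These are (2.3) and (2.4) below, which we rederive for exponential costs.

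The fluctuation results in this list concern the optimal value. To reach the solution itself we add two ingredients. The first is a coupling that removes the global constraint on the dual solution at the price of $O(\log n)$ entries. It adapts the tree–function bijections of Joyal (1981) and Eğecioğlu and Remmel (1986). The second is an identity that reduces the potentials to an i.i.d. sample.

### 1.2 Proof sketch

The idea is to replace the solved instance $Y$ by one that is generated by a local rule. Given *potentials* $v\in\mathbb R^n$ and independent exponential variables $(\xi_{ij})_{i,j\le n}$ of mean $n$, define
$$
Y^*_{ij}:=\xi_{ij}+(v_j-v_i)_+\quad(i\ne j),\qquad W_i^*:=Y^*_{ii}:=\min_{1\le j\le n}\{\xi_{ij}+(v_i-v_j)_+\}. \tag{1.3}
$$
Then $Y^*_{ij}\ge v_j-v_i+W_i^*$. Summing this along a permutation shows that the identity is optimal for $Y^*$. We write $R_i^*$ and $S_n^*(\phi)$ for the statistics computed from $Y^*$, and $F_n$ for the empirical distribution function of $v_1,\dots,v_n$.

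With the right law for the potentials, $Y^*$ is almost an exact copy of $Y$.

**Theorem 1.3 (Representation).** *Let the costs be standard exponential. Let $v$ be independent of $\xi$, and let $(v_2-v_1,\dots,v_n-v_1)$ have the density*
$$
\frac{n!}{n^{n+1}}\exp\Big(-n\int F_n(1-F_n)\,\mathrm dt\Big). \tag{1.4}
$$
*Then $Y$ and $(v,Y^*)$ can be coupled so that*

*(i) $W_i=W_i^*$ and $R_i=R_i^*$ for all $i$;*

*(ii) the expected number of entries in which $Y$ and $Y^*$ differ is at most $2(1+\log n)$;*

*(iii) $Y_{ij}\ge v_j-v_i+W_i$ for all $i,j$.*

We next compare (1.4) with an i.i.d. sample. Let $\psi_1,\psi_2,\dots$ be the nonconstant orthonormal Legendre polynomials on $[0,1]$, so that $\psi_1(u)=\sqrt3(2u-1)$, and set
$$
\zeta_{n,k}:=n^{-1/2}\sum_{i=1}^n\psi_k(F(v_i)).
$$
A common shift of the potentials does not change $Y^*$. We choose the shift so that $\zeta_{n,1}$ equals an independent standard normal variable conditioned to lie in $(-\sqrt{3n},\sqrt{3n})$. Let $\mathrm Q_n$ be the resulting law of $(v,\xi)$. Let $\mathrm P_n$ be the law of $(v,\xi)$ when the potentials are instead i.i.d. logistic.

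**Theorem 1.4 (Change of measure).** *The law $\mathrm Q_n$ is absolutely continuous with respect to $\mathrm P_n$, and*
$$
\Lambda_n:=\frac{\mathrm{dQ}_n}{\mathrm{dP}_n}=\frac{1+o_{\mathrm P_n}(1)}{\sqrt3}\exp\Big(\sum_{k\ge2}\frac{\zeta_{n,k}^2}{k(k+1)}\Big). \tag{1.5}
$$

Under $\mathrm P_n$ the model is a sparse random graph with independent labels, and each input has only a local effect.

**Theorem 1.5 (Independent potentials).** *For every local statistic there is a constant $m(\phi)$ such that, under $\mathrm P_n$,*
$$
\big(n^{-1/2}\{S_n^*(\phi)-n\,m(\phi)\},\ \zeta_{n,1},\ \zeta_{n,2},\dots\big)
$$
*converges in finite-dimensional distributions to a centered Gaussian sequence $(\bar S,\zeta_1,\zeta_2,\dots)$. The $\zeta_k$ are independent and standard.*

Put $\tau^2:=\operatorname{Var}[\bar S]$ and $h_k:=\operatorname{Cov}[\bar S,\zeta_k]$. The $h_k$ are the Legendre coefficients of the limiting Hájek projection of the statistic onto the potentials. The tilt (1.5) only inflates the variances of the $\zeta_k$. The limit therefore remains Gaussian, with
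$$
\sigma^2(\phi)=\tau^2+2\sum_{k\ge2}\frac{h_k^2}{(k-1)(k+2)}. \tag{1.6}
$$

## 2 Proof of the main results

**Notation.** An event has *overwhelming probability* if its complement has probability $O(n^{-b})$ for every $b$. We write $\operatorname{polylog}$ for a quantity bounded by a fixed power of $\log n$. Set $\ell:=(\log n)^2$ and $M:=K+2\ell$. Let $\mathcal G$ be the directed graph, loops allowed, whose arcs are the pairs $(i,j)$ with $\xi_{ij}\le M$. The lemmas are proved in the appendix.

**Lemma 2.1.** *Consider (1.3) in any size $N\in[n,n^2]$, with i.i.d. logistic potentials. With overwhelming probability, uniformly in $N$, we have $\max_iW_i^*\le\ell$ and $\max_i|v_i|\le\ell/2$, and all in-degrees and out-degrees of $\mathcal G$ are at most $8M$.*

### Proof of Theorem 1.1

Local statistics form a vector space, since $K$ and $r$ can always be increased. By the Cramér–Wold device it suffices to treat one statistic.

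**Step I. The limit of $S_n^*$ under $\mathrm Q_n$.** Write $\bar S_n:=n^{-1/2}\{S_n^*(\phi)-nm(\phi)\}$. Under $\mathrm P_n$, the terms with $k>b$ in the exponent of (1.5) are nonnegative and have total mean $1/(b+1)$. Theorems 1.4 and 1.5 therefore give
$$
(\bar S_n,\Lambda_n)\longrightarrow(\bar S,\Lambda)\ \text{ in distribution},\qquad \Lambda:=\frac1{\sqrt3}\exp\Big(\sum_{k\ge2}\frac{\zeta_k^2}{k(k+1)}\Big).
$$
For $k\ge2$ set
$$
w_k:=\Big(1-\frac2{k(k+1)}\Big)^{-1}=\frac{k(k+1)}{(k-1)(k+2)}.
$$
The product $\prod_{k\ge2}w_k$ telescopes to $3$, so $\mathrm E[\Lambda]=3^{-1/2}\prod_{k\ge2}w_k^{1/2}=1$. The nonnegative variables $\Lambda_n$ also have mean one. Hence
$$
(\Lambda_n)\ \text{is uniformly integrable under }\mathrm P_n. \tag{2.1}
$$
It follows that the $\mathrm Q_n$-law of $\bar S_n$ converges to the law of $\bar S$ weighted by $\Lambda$.

Write $\bar S=\bar S_0+\sum_kh_k\zeta_k$, where $\bar S_0$ is Gaussian and independent of the $\zeta_k$. Weighting by $\Lambda$ preserves independence, leaves the laws of $\bar S_0$ and $\zeta_1$ unchanged, and gives $\zeta_k$ the law $N(0,w_k)$ for $k\ge2$. The weighted law of $\bar S$ is thus centered Gaussian with variance (1.6).

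**Step II. Exponential costs.** Use the coupling of Theorem 1.3. By (2.1), the event of Lemma 2.1 has $\mathrm Q_n$-probability tending to one. By Markov's inequality, $Y$ and $Y^*$ differ in at most $\ell$ entries with probability tending to one.

On these two events $\Gamma(Y^*)\subset\mathcal G$, because $\xi_{ij}\le Y^*_{ij}$ for $i\neq j$. The diagonals of $Y$ and $Y^*$ agree, so $\Gamma(Y)$ differs from $\Gamma(Y^*)$ in at most $\ell$ arcs. Both graphs therefore have polylogarithmic degrees. Only polylogarithmically many balls differ, and $\phi$ is polylogarithmic on each of them. Hence $|S_n(\phi)-S_n^*(\phi)|\le\operatorname{polylog}$ with probability tending to one.

**Step III. General costs.** Let $C'$ satisfy (A), with $\alpha\le1$ without loss of generality, and let $C$ be exponential. Put $\delta:=(M+1)/n$. The squared Hellinger distance between the laws of $C_{11}\wedge\delta$ and $C'_{11}\wedge\delta$ is at most
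$$
\int_0^\delta\big(\sqrt{\varrho(x)}-e^{-x/2}\big)^2\mathrm dx+\big(\mathrm P(C'_{11}\ge\delta)^{1/2}-e^{-\delta/2}\big)^2=O(\delta^{1+2\alpha}).
$$
Since $n^2\delta^{1+2\alpha}\to0$, we can couple the matrices so that $C\wedge\delta=C'\wedge\delta$ entrywise with probability tending to one.

Let $\pi$ be optimal for $C$, and put $Y'_{ij}:=nC'_{i\pi(j)}$. On the events above, $v_j-v_i+W_i\le2\ell<M+1$ for all $i,j$. So $Y'$ has the same diagonal as $Y$ and satisfies Theorem 1.3(iii), with strict inequality wherever $Y'_{ij}\ne Y_{ij}$.

Summing along a permutation shows that any permutation using such an entry is strictly worse than the identity. So is every other non-identity permutation, because the optimum for $C$ is almost surely unique. Thus $\pi$ is the unique optimum for $C'$. Finally, $\Gamma(Y')=\Gamma(Y)$, as these graphs involve only entries of size at most $M$. ∎

### Proof of Theorem 1.3

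Call a map $p:\{1,\dots,n\}\to\{1,\dots,n\}$ a *rooted tree* if it has exactly one cycle and that cycle is a fixed point.

**Step I. Dual variables.** By symmetry, $Y$ has density $n!\prod_{i,j}(n^{-1}e^{-y_{ij}/n})$ on the set of nonnegative matrices for which the identity is optimal.

Give the arc $(i,j)$ the length $Y_{ij}-Y_{ii}$. Almost surely all cycles have positive length and shortest paths are unique. Choose a root $o$ uniformly and independently. Let $-v_i$ be the length of the shortest path from $i$ to $o$, and let $p(i)$ be the next vertex on that path, with $p(o):=o$. Put $a_i:=v_i-Y_{ii}$. Then $p$ is a rooted tree, and
$$
Y_{ij}\ge v_j-a_i,\qquad\text{with equality exactly when }j\in\{i,p(i)\}.
$$
This gives (iii). Conversely, if a nonnegative matrix satisfies these relations for a rooted tree $p$, then the identity is optimal and $p$ is the shortest-path tree.

For fixed $p$, the $2n-1$ entries at which equality holds determine $(v,a)$ through
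$$
v_o=0,\qquad v_i=v_{p(i)}-Y_{ip(i)}+Y_{ii}\ \ (i\ne o),\qquad a_i=v_i-Y_{ii}.
$$
This linear map has determinant $\pm1$, as is seen by working outward from the root. Those entries are nonnegative exactly when $a_i\le v_i\wedge v_{p(i)}$ for all $i$. By lack of memory, given $(p,v,a)$,
$$
Y_{ij}=\begin{cases}v_j-a_i,& j\in\{i,p(i)\},\\ (v_j-a_i)_++\eta_{ij},&\text{otherwise},\end{cases} \tag{2.2}
$$
where the $\eta_{ij}$ are independent exponential variables of mean $n$.

Shift $(v,a)$ so that $v_1=0$, which has unit Jacobian. Put
$$
H(a):=\frac1n\sum_j(v_j-a)_+=\int_a^\infty(1-F_n)\,\mathrm dt .
$$
Integrating out the remaining entries, and including the factor $1/n$ for the root, shows that $(p,v,a)$ has density
$$
\frac{n!}{n^{2n}}\prod_{i=1}^ne^{-H(a_i)}\,\mathbf 1\big(a_i\le v_i\wedge v_{p(i)}\big). \tag{2.3}
$$

**Step II. Summing over trees.** Call a map $q$ *admissible* if $v_{q(i)}\ge a_i$ for all $i$. By (2.3), given $(v,a)$ the tree $p$ is uniform among admissible rooted trees.

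**Lemma 2.2.** *Suppose that the $v_i$ are distinct and $a_i\le v_i$ for all $i$. There is a bijection $q\mapsto(p,z)$ from admissible maps onto pairs of an admissible rooted tree $p$ and a vertex $z$, with the following properties. The maps $p$ and $q$ differ at no more than $c(q)$ points, where $c(q)$ is the number of cycles of $q$. At each such point $b$ we have $v_{p(b)}\wedge v_{q(b)}\ge v_b$. Moreover, $\mathrm E[c(q)]\le1+\log n$ when $q$ is a uniform admissible map.*

For almost every $a$, the number of admissible maps is $\prod_i\{-nH'(a_i)\}$. The number of admissible rooted trees is smaller by the factor $n$. Hence $(v,a)$ has density
$$
\frac{n!}{n^{n+1}}\prod_{i=1}^n\{-H'(a_i)\}\,e^{-H(a_i)}\,\mathbf 1(a_i\le v_i). \tag{2.4}
$$
The $i$-th factor integrates over $a_i$ to $e^{-H(v_i)}$, and
$$
\sum_iH(v_i)=\frac1n\sum_{i<j}|v_i-v_j|=n\int F_n(1-F_n)\,\mathrm dt .
$$
So $v$ has the density (1.4). Given $v$, the $a_i$ are independent, with $\mathrm P(a_i\le a\mid v)=e^{-H(a)+H(v_i)}$ for $a\le v_i$.

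**Step III. The coupling.** In the model (1.3), put $a_i^*:=v_i-W_i^*=\max_j\{v_i\wedge v_j-\xi_{ij}\}$, and let $q(i)$ be the maximizing index. Given $v$, the rows are independent, and
$$
\mathrm P\big(a_i^*\in\mathrm da,\ q(i)=j\mid v\big)=\frac1n\,\mathbf 1(a\le v_i\wedge v_j)\exp\Big(-\int_a^{v_i}(1-F_n)\,\mathrm dt\Big)\mathrm da. \tag{2.5}
$$
Thus $a^*$ has the same conditional law as $a$, and given $(v,a^*)$ the map $q$ is a uniform admissible map. By lack of memory, $Y^*$ is then given by the rule (2.2), with $(q,a^*)$ in place of $(p,a)$.

Now build $Y$ and $Y^*$ from the same $(v,a,\eta)$, taking $p$ to be the tree that Lemma 2.2 assigns to $q$. This $p$ is uniform, as required. The diagonals agree, and the matrices differ in at most $2c(q)$ entries, which proves (ii).

An entry that differs lies in a position $(b,j)$ with $v_j\ge v_b$. It is therefore at least $v_b-a_b=W_b$ in both matrices, and it does not contribute to the rank. This proves (i). ∎

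### Proof of Theorem 1.4

Let
$$
A_n:=n\int(F_n-F)^2\,\mathrm dt=n\int\frac{(F_n-F)^2}{F(1-F)}\,\mathrm dF .
$$
This is the statistic of Anderson and Darling (1952). Its classical expansion (Durbin and Knott, 1972) is
$$
A_n=\sum_{k\ge1}\frac{\zeta_{n,k}^2}{k(k+1)}.
$$

We have $\int F(1-F)\,\mathrm dt=1$ and
$$
F_n(1-F_n)=F(1-F)+(F_n-F)(1-2F)-(F_n-F)^2 .
$$
The function $x\mapsto\int\{\mathbf 1(x\le t)-F(t)\}\{1-2F(t)\}\,\mathrm dt$ has derivative $-(\log f)'(x)$ and has mean zero under $F$. Since $\int\log f\,\mathrm dF=-2$, it equals $-\log f(x)-2$. Consequently
$$
\exp\Big(-n\int F_n(1-F_n)\,\mathrm dt\Big)=e^{\,n+A_n}\prod_{i=1}^nf(v_i).
$$

As a function of a common shift of the potentials, $\zeta_{n,1}$ is an increasing diffeomorphism onto $(-\sqrt{3n},\sqrt{3n})$, with derivative $2\sqrt{3/n}\sum_if(v_i)$. If $\gamma_n$ denotes the conditioned normal density, then
$$
\Lambda_n=\frac{n!\,e^n}{n^{n+1}}\;e^{A_n}\,\gamma_n(\zeta_{n,1})\cdot2\sqrt{3n}\cdot\frac1n\sum_{i=1}^nf(v_i).
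$$
The first factor is asymptotic to $\sqrt{2\pi/n}$. The last average tends to $\int f\,\mathrm dF=1/6$ under $\mathrm P_n$. The factor $e^{-\zeta_{n,1}^2/2}$ in $\gamma_n$ cancels the term $k=1$ of $A_n$. This gives (1.5). ∎

### Proof of Theorem 1.5

Let $u$ be a finite linear combination of the functions $\psi_k\circ F$. By the Cramér–Wold device, it suffices to prove a CLT for $S_n^*(\phi)+\sum_iu(v_i)$, centered at $n$ times a constant. The second sum has mean zero.

**Step I. Localization.** Let $T$ be this statistic, computed with $W_i^*\wedge\ell$ in place of $W_i^*$. By Lemma 2.1 the replacement changes nothing with overwhelming probability.

Mark each vertex of $\mathcal G$ with its potential and each arc with its variable $\xi_{ij}$. After the replacement, $\Gamma(Y^*)$ is always a subgraph of $\mathcal G$. Also $W_i^*\wedge\ell$ is determined by the arcs of $\mathcal G$ leaving $i$ and the marks at their ends. Hence the $i$-th summand of $T$ is a function of the marked ball of radius $r+1$ about $i$ in $\mathcal G$, and this function depends on $n$ only through $\ell$.

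Each summand is always bounded by a power of $n$, and is polylogarithmic with overwhelming probability. Exceptional events therefore contribute $O(n^{-b})$, for every $b$, to all the expectations below.

The statistic $T$ is a function of the independent rows $X_i:=(v_i,\xi_{i1},\dots,\xi_{in})$. Let $X'$ be an independent copy of $X$, and let $t_1,\dots,t_n$ be independent uniform variables. Define $X^{(j)}$ by replacing $X_i$ with $X_i'$ whenever $t_i<t_j$. Let $\Delta_j(\cdot)$ denote the decrease in $T$ when the $j$-th row of its argument is replaced by $X_j'$. Put
$$
D_j:=\Delta_j(X)\,\Delta_j(X^{(j)}),\qquad D:=\frac12\sum_jD_j,\qquad s^2:=\operatorname{Var}[T].
$$
Lemma 2.3 and Theorem 2.2 of Chatterjee (2008), together with Jensen's inequality, give $s^2=\mathrm E[D]$ and, if $s>0$,
$$
d_{\mathrm W}\Big(\frac{T-\mathrm E[T]}s,\,N(0,1)\Big)\le\frac{\sqrt{\operatorname{Var}[D]}}{s^2}+\frac1{2s^3}\sum_j\mathrm E|\Delta_j(X)|^3. \tag{2.6}
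$$
Here $d_{\mathrm W}$ is the Wasserstein distance.

Let $\mathcal G^+$ be the union of the graphs $\mathcal G$ built from $X$ and from $X'$. Color its arcs by their origin, keep their marks, and mark vertex $i$ by $(v_i,v_i',t_i)$. Replacing row $j$ affects only summands within distance $r+1$ of $j$ in $\mathcal G^+$. So $D_j$ is a function of the marked ball of radius $2r+2$ about $j$ in $\mathcal G^+$. Both $D_j$ and $\Delta_j(X)$ are polylogarithmic with overwhelming probability.

**Step II. Convergence of the mean and variance.**

**Lemma 2.3.** *Fix a radius. Construct $\mathcal G^+$ in sizes $n$ and $N\in[n,n^2]$, using the same threshold $M$. The laws of the two marked balls about vertex $1$ are within total variation distance $\operatorname{polylog}/n$.*

By symmetry, $\mathrm E[T]/n$ is the mean of the first summand, and $s^2/n=\mathrm E[D_1]/2$. Both are expectations of functions of such a ball. In size $N\le n^2$, Lemma 2.1 allows the cutoff $(\log N)^2$ to be changed to $(\log n)^2$ with negligible error.

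Lemma 2.3 now shows that each of these two quantities differs between sizes $n$ and $N$ by at most $\operatorname{polylog}/n$. Summing along $n,n^2,n^4,\dots$ shows that both are Cauchy sequences. Thus, for some constants $m$ and $s_\infty^2$,
$$
\mathrm E[T]=nm+O(\operatorname{polylog}),\qquad s^2/n\to s_\infty^2 .
$$

**Step III. Normal approximation.** If $s_\infty=0$, Chebyshev's inequality gives the degenerate normal limit.

Otherwise, regard $D$ as a function of the independent triples $(X_i,X_i',t_i)$. Resampling the $i$-th triple changes only those $D_j$ for which $j$ is within distance $2r+2$ of $i$ in the old or the new graph $\mathcal G^+$. With overwhelming probability there are polylogarithmically many such terms, each of polylogarithmic size. The Efron–Stein inequality yields $\operatorname{Var}[D]\le n\operatorname{polylog}$. The right side of (2.6) is then at most $n^{-1/2}\operatorname{polylog}$, which tends to zero. ∎

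### Proof of Theorem 1.2

By Theorem 1.3(i) and Step III of the proof of Theorem 1.1, we may work with the $W_i^*$ under $\mathrm Q_n$. We first work under $\mathrm P_n$.

By (2.5), given $v$ the $W_i^*$ are independent, and $\mathrm P(W_i^*>t\mid v)=g_{n,t}(v_i)$, where
$$
g_{n,t}(x):=\exp\Big(-\int_{x-t}^x(1-F_n)\Big).
$$
Replacing $F_n$ by $F$ in this formula gives $g_t$, and direct integration gives $\int g_t\,\mathrm dF=t/(e^t-1)$. Hence $G_n=G_n^0+G_n^1$, where
$$
G_n^0(t):=\frac1{\sqrt n}\sum_i\{\mathbf 1(W_i^*>t)-g_{n,t}(v_i)\},\qquad G_n^1(t):=\sqrt n\Big(\int g_{n,t}\,\mathrm dF_n-\int g_t\,\mathrm dF\Big).
$$

**Lemma 2.4.** *Let $Z_n:=\sqrt n(F_n-F)$ and $\kappa_t(x):=-g_t'(x)+\int_x^{x+t}g_t\,\mathrm dF$. Then $|\kappa_t|\le1$. Under $\mathrm P_n$, in probability,*
$$
\sup_{t,x}|g_{n,t}(x)-g_t(x)|\to0\qquad\text{and}\qquad\sup_t\Big|G_n^1(t)-\int Z_n\kappa_t\,\mathrm dx\Big|\to0 .
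$$

**Step I. Tightness.** Given $v$, the process $G_n^0$ is the centered empirical process of independent variables. By Lemma 2.4, their average distribution function converges uniformly, in probability, to a continuous one. Under this condition such a process is asymptotically tight (van der Vaart and Wellner, 1996, Theorem 2.11.1, applied to half-lines).

Since $\int\sqrt{F(1-F)}\,\mathrm dx<\infty$, the sequence $Z_n$ converges weakly in $L^1(\mathbb R)$ (del Barrio, Giné and Matrán, 1999, Theorem 2.1). The map $Z\mapsto(\int Z\kappa_t)_{t>0}$ is continuous from $L^1$ to $\ell^\infty$, so $G_n^1$ is asymptotically tight as well. By (2.1), asymptotic tightness passes from $\mathrm P_n$ to $\mathrm Q_n$.

**Step II. The covariance.** Apply Lindeberg's theorem conditionally on $v$. It shows that $G_n^0$ is asymptotically Gaussian and independent of the $\zeta_{n,k}$, with covariance $\int(g_{s\vee t}-g_sg_t)\,\mathrm dF$.

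The term $\int Z_n\kappa_t$ is a normalized sum of i.i.d. square-integrable functions of the potentials. Its limit is $\sum_kh_k(t)\zeta_k$, where
$$
h_k(t)=\int\kappa_t(x)\int_0^{F(x)}\psi_k(y)\,\mathrm dy\,\mathrm dx=-\frac1{k(k+1)}\int\kappa_t\,\psi_k'(F)\,\mathrm dF .
$$
The second equality uses Legendre's equation $\{y(1-y)\psi_k'\}'=-k(k+1)\psi_k$.

We have $g_t'(x)=g_t(x)\{F(x)-F(x-t)\}$, so Fubini's theorem gives $\int_x^\infty\kappa_t\,\mathrm dF=-f(x)J_t(x)$. This vanishes as $x\to\pm\infty$. Since $|\kappa_t|\le1$, it follows that $J_t$ is bounded. Integration by parts now gives
$$
h_k(t)=\frac1{k(k+1)}\int J_t\,F(1-F)\,\psi_k''(F)\,\mathrm dF .
$$
In particular $h_1(t)=0$.

The associated Legendre functions $y(1-y)\psi_k''(y)$, $k\ge2$, form a complete orthogonal system in $L^2(0,1)$, with squared norms $(k-1)k(k+1)(k+2)$. Parseval's identity yields
$$
\sum_{k\ge2}w_kh_k(s)h_k(t)=\int J_sJ_t\,\mathrm dF .
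$$
As in Step I of the proof of Theorem 1.1, passing to $\mathrm Q_n$ gives $\zeta_k$ the variance $w_k$ and leaves the limit of $G_n^0$ unchanged. This proves (1.2). ∎

## Appendix: Proofs of the propositions and lemmas

### A.1 Proof of Proposition 1.1

By Theorem 1.3(i) we may use the ranks $R_i^*$, which are independent given $v$. Condition also on $a_i^*=a$ and $q(i)=j$, so that $W_i^*=v_i-a$ and row $i$ is described by (2.2).

If $v_j<v_i$, then the entry $v_j-a$ is smaller than $W_i^*$, and $R_i^*\ge2$. Suppose instead that $v_j\ge v_i$. An entry in a column $l\notin\{i,j\}$ is at least $W_i^*$ with probability
$$
\exp\Big(-\frac1n\big\{v_i-a-(v_l-a)_+\big\}_+\Big)=\exp\Big(-\frac1n\int_a^{v_i}\mathbf 1(v_l\le t)\,\mathrm dt\Big). \tag{A.1}
$$
The right side equals one for $l\in\{i,j\}$. Hence $R_i^*=1$ with conditional probability $\exp(-\int_a^{v_i}F_n)$. Multiplying by (2.5), the two integrals of $F_n$ cancel, and we obtain
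$$
\mathrm P(R_i^*=1\mid v)=\sum_{j:\,v_j\ge v_i}\frac1n\int_{-\infty}^{v_i}e^{-(v_i-a)}\,\mathrm da=\frac{\#\{j:v_j\ge v_i\}}n .
$$
As $i$ varies, these probabilities run through $1/n,2/n,\dots,1$, whatever the value of $v$. This proves the product formula, and the variance follows from it. The normal limit follows from Lindeberg's theorem and Step III of the proof of Theorem 1.1. ∎

### A.2 Proof of Proposition 1.2

By (1.6), $\sigma^2(\phi)\ge\tau^2$. The proof of Theorem 1.5 shows that $\tau^2=\lim\operatorname{Var}_{\mathrm P_n}[S_n^*(\phi)]/n$. The rows are independent given $v$, so
$$
\tau^2\ge\liminf_n\mathrm E\big[\operatorname{Var}[\phi(W_1^*,R_1^*)\mid v]\big].
$$

Fix $v_1=x$. By (2.5), (A.1), the Glivenko–Cantelli theorem and Poisson approximation, the conditional law of $(W_1^*,R_1^*)$ given $v$ converges in total variation, in probability, to the following law. The variable $W$ has density $\{1-F(x-t)\}g_t(x)$ at $t>0$. Given $W=t$, the variable $R-1$ is the sum of independent Bernoulli and Poisson variables with respective means
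$$
\frac{F(x)-F(x-t)}{1-F(x-t)}\in(0,1)\qquad\text{and}\qquad\int_{x-t}^xF(y)\,\mathrm dy>0 .
$$
For every $x$, this law has a positive density on $(0,\infty)\times\{1,2,\dots\}$, so $\phi$ has positive variance under it. Bounded convergence gives $\tau^2>0$. ∎

### A.3 Proof of Lemma 2.1

The logistic law satisfies $\mathrm P(|v_1|>\ell/2)\le2e^{-\ell/2}$. Also
$$
W_1^*\le(v_1)_++\min\{\xi_{1j}:j\ne1,\ v_j\ge0\}.
$$
The minimum exceeds $\ell/2$ with probability $\{(1+e^{-\ell/(2N)})/2\}^{N-1}$, which is at most $e^{-\ell/5}$ for large $n$. Each in-degree or out-degree is binomial with mean at most $M$, so it exceeds $8M$ with probability at most $(e/8)^{8M}$. A union bound over at most $n^2$ vertices completes the proof. ∎

### A.4 Proof of Lemma 2.2

Let $q$ be admissible, with $c$ cycles. Let $z_1,\dots,z_c$ be the vertices of largest potential in these cycles, ordered by increasing potential. Let $b_l$ be the predecessor of $z_l$ in its cycle. Define
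$$
p(b_l):=z_{l+1}\quad(l<c),\qquad p(b_c):=b_c,\qquad z:=z_1,
$$
and let $p=q$ at all other vertices. This joins the cycles into one path from $z_1$ to the root $b_c$, so $p$ is a rooted tree. Both $q(b_l)$ and $p(b_l)$ have potential at least $v_{b_l}\ge a_{b_l}$. In particular $p$ is admissible.

Conversely, given $(p,z)$, cut the path from $z$ to the root just before each new strict record of the potential. Close each piece into a cycle by sending its last vertex to its first. The first vertex has the largest potential in its piece, so the new map is admissible. The two constructions are inverse to each other.

To bound the number of cycles, let $z$ be the vertex with the $k$-th largest potential. Reveal $q(z),q^2(z),\dots$ one at a time. Stop on reaching either a previously visited vertex or one of the $k$ vertices of potential at least $v_z$.

Every step starts at a vertex $i$ with $a_i\le v_i\le v_z$. All $k$ of those vertices are therefore admissible targets, and they are equally likely. Now $z$ has the largest potential in a cycle only if the process stops at $z$, which has probability at most $1/k$. Summing over $k$ gives $\mathrm E[c(q)]\le1+\log n$. ∎

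### A.5 Proof of Lemma 2.3

Consider the Galton–Watson tree in which each vertex has, for each of the two colors and two orientations, an independent Poisson$(M)$ number of children. Give the arcs independent uniform marks on $[0,M]$, and give the vertices independent marks distributed as $(v_1,v_1',t_1)$. We compare the ball in any size $N\in[n,n^2]$ with the ball in this tree.

Explore $\mathcal G^+$ from vertex $1$ in breadth-first order. Its vertex marks are i.i.d. and independent of its arcs. Suppose that $d$ vertices have been discovered. The arcs of a given color and orientation between the current vertex and the undiscovered vertices come from $N-d$ independent trials. Each trial produces a mark in $\mathrm dx\subset[0,M]$ with probability $N^{-1}e^{-x/N}\mathrm dx$.

The resulting point process is within total variation distance $O(M(M+d)/N)$ of a unit-rate Poisson process on $[0,M]$. The same bound holds for the probability of a loop, of a further arc to a discovered vertex, or of two arcs to the same new vertex.

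With overwhelming probability the ball in the tree has polylogarithmically many vertices. Summing the errors over the exploration shows that the two balls can be coupled to agree outside an event of probability $\operatorname{polylog}/n$. The law of the tree does not depend on $N$, so the claim follows from the triangle inequality. ∎

### A.6 Proof of Lemma 2.4

Both $g_t'(x)$ and $\int_x^{x+t}g_t\,\mathrm dF$ lie in $[0,1]$, so $|\kappa_t|\le1$.

Put $I_t(x):=\int_{x-t}^xZ_n$. Then $g_{n,t}=g_t\exp(n^{-1/2}I_t)$ and $|I_t|\le\|Z_n\|_1$. Since $\mathrm E\|Z_n\|_1\le\int\sqrt{F(1-F)}\,\mathrm dx<\infty$, we have $\|Z_n\|_1=O_{\mathrm P}(1)$. This proves the first limit. It also shows that, uniformly in $t$,
$$
G_n^1(t)=\int g_t\,\mathrm dZ_n+\int g_tI_t\,\mathrm dF_n+O_{\mathrm P}(n^{-1/2}).
$$
The function $g_t$ is monotone with values in $[0,1]$, and $I_t$ has total variation at most $2\|Z_n\|_1$. So $g_tI_t$ has total variation at most $3\|Z_n\|_1$. Replacing $\mathrm dF_n$ by $\mathrm dF$ in the second integral therefore costs at most $3\|Z_n\|_1\|F_n-F\|_\infty=o_{\mathrm P}(1)$. Integration by parts in the first integral and Fubini's theorem in the second turn their sum into $\int Z_n\kappa_t\,\mathrm dx$. ∎
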